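\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Construction of Hadamard Matrices over Arbitrary Zero-Sum Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The problem of which finite sets can supply the entries of large Hadamard matrices is studied. For every $s\ge2$, arbitrarily large square arrays on $s$ letters are constructed whose rows become orthogonal whenever the letters are replaced by unitary matrices with sum zero. These unitary matrices need not commute or be closed under multiplication. Consequently, a finite set of roots of unity contains the entries of arbitrarily large complex Hadamard matrices if and only if some nonempty sum of its elements, with repetitions allowed, vanishes. The same criterion holds for sets of unitary matrices over a cyclotomic field. Moreover, one array gives a generalized Hadamard matrix over every group of order $s$, under every labelling of the group.
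\end{abstract}

\section{Introduction}

Hadamard matrices were extended by Butson \cite{Butson} from the alphabet $\{1,-1\}$ to the alphabet of all $q$th roots of unity. More generally, let $S$ be a finite set of unitary matrices of the same order. An $n\times n$ block matrix $H$ with blocks in $S$ is a {\em Hadamard matrix over $S$} if $HH^*=nI$. The average of its blocks has norm at most $n^{-1/2}$, so large examples exist only if $0$ is in the convex hull of $S$. This raises the question of whether a vanishing sum $u_0+\cdots+u_{s-1}=0$ of elements of $S$ is sufficient.

If the sum is a regular polygon, the Fourier matrix gives an answer. If $s$ is a prime power, an answer comes from the spread construction, which goes back to Dillon \cite{Dillon} and is recalled in Example \ref{ex-spread}. However, there are vanishing sums of neither kind, even among roots of unity \cite{LL}. The best known instance of the question arises when $S$ is a finite group acting on the nontrivial part of its regular representation. Then $H$ is a {\em generalized Hadamard} (GH) matrix. The GH matrices in the literature are all over $p$-groups \cite{EFO}, and it has been conjectured that no others exist \cite{Hiramine,Kido}.

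In this paper the question is answered affirmatively for every vanishing sum. The results depend on each other as follows.
\begin{enumerate}
\item The main result is that a single array on $s$ letters works for all vanishing sums of length $s$ (Theorem \ref{thm-main} in Section 2).
\item After direct sums and orthogonal transformations, the nonzero entries of a vector-valued matrix can be prescribed up to sign, subject only to their second moments (Theorem \ref{thm-sign} in Section 3). The signs can be removed when a group acts without fixed vectors (Theorem \ref{thm-pos} in Section 4).
\item The resulting matrices are sparse. They are assembled into GH matrices over abelian groups (Theorem \ref{thm-gh} in Section 5), which serve to split a large function space into subspaces of bounded dimension (Theorem \ref{thm-tile} in Section 6).
\item The main result is proved in Section 7, where it is used to characterize the admissible alphabets over cyclotomic fields (Theorem \ref{thm-iff}).
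\end{enumerate}

Several known ideas are involved. Products of Hadamard matrices with delay matrices in independent variables, used in Lemma \ref{lem-move}, appear in the work of Wang, Ma, Gong and Xue \cite{WMGX}. Changing signs by quadratic Gauss sums is a device of de Launey and Dawson \cite{dLD}. Lemma \ref{lem-product} is close to Craigen's products over signed groups \cite{Craigen}. Assembling a matrix from blocks with orthogonal ranges is due to Wallis \cite{Wallis}, McFarland \cite{McF} and Kharaghani \cite{Khar}.

The next section fixes the notation and lists the results quoted without proof. Sections 3--7 contain the constructions, and Section 8 gives some open problems.

\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $[n]=\{0,\ldots,n-1\}$. The identity and all-one matrices are $I$ and $J$.
\item For a finite multiset $\mu$ in a rational vector space, $\Cov(\mu)=\sum_{x\in\mu}x\otimes x$. For a matrix $M$, $\Cov(M)$ refers to the multiset of its entries.
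\item $\sim$ denotes equality up to a positive rational factor.
\item All random choices have finitely many outcomes and rational probabilities, so they can be regarded as multisets.
\end{itemize}

\subsection{Letters and Universal Matrices}

Let $\Lambda$ be the group ring $\Q[\Z_s]$ modulo the sum of the group elements. The images $e_0,\ldots,e_{s-1}$ of the group elements are called {\em letters}. Thus $e_ie_j=e_{i+j}$ and $\sum e_i=0$. A {\em substitution} is a tuple $u=(u_0,\ldots,u_{s-1})$ of unitary matrices with sum zero. Replacing $e_i$ by $u_i$ linearly turns a matrix $M$ over $\Lambda$ into a complex matrix $M(u)$.

\begin{definition}
A square matrix $M$ over $\Lambda$ is {\em universal of weight $w$} if $M(u)M(u)^*=wI$ for every substitution $u$.
\end{definition}

The Kronecker product of universal matrices $M,M'$ is universal of weight $ww'$. Indeed, the matrices $w'^{-1/2}M'(u_i,u_{i+1},\ldots,u_{i-1})$, $i\in\Z_s$, form a substitution, which can be applied to $M$.

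\begin{example}\label{ex-spread}
Let $s$ be a prime power. Label $s$ of the $s+1$ lines through the origin of $\F_s^2$ by the distinct letters and the remaining line by $e_0$. Let $f$ be the sum of the indicator functions of the lines multiplied by their labels. Every value of $f$ is a letter, and every Fourier coefficient is $s$ times a letter. Hence $(f(x-y))$ is universal.
\end{example}

\begin{theorem}\label{thm-main}
For every $s\ge2$ there are symmetric universal matrices of arbitrarily large order $n$ and weight $n$, all of whose entries are letters.
\end{theorem}

\subsection{Weighing Matrices over Groups}

Let $G$ be an abelian group of order $\sigma>1$, and let $\A$ be $\Q[G]$ modulo $\sum_{g\in G}g$, with the involution $g^*=g^{-1}$. A {\em $G$-weighing matrix} of weight $w$ is a square matrix $W$ with entries in $G\cup\{0\}$ such that $WW^*=wI$ over $\A$. Then $W^*W=wI$ as well. A matrix is {\em full} if it has no zero entry. The GH matrices over $G$ are the full $G$-weighing matrices, and they are closed under Kronecker products.

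\subsection{Known Results}

\begin{itemize}
\item[(F1)] Every positive integer divides the order of a real Hadamard matrix, by Paley's construction and Dirichlet's theorem. There is a real Hadamard matrix of order $4x^4$ for every odd $x$ \cite{MX}.
\item[(F2)] For a prime $\ell\equiv1\pmod n$ there are $(0,1)$-matrices $A_i$ ($i\in\Z_n$) of order $\ell+1$, with sum $J-I$, such that $\ell^{-1/2}\sum\theta(i)A_i$ is unitary for every nontrivial character $\theta$ of $\Z_n$. They can be taken symmetric if $\ell\equiv1\pmod{2n}$. These are the classical generalized conference matrices \cite{JK}.
\item[(F3)] There are arbitrarily large families of anticommuting symmetric signed permutation matrices $\Gamma_i$ with disjoint supports. Take Kronecker products with $\mathrm{diag}(1,-1)$ in the factors before the $i$th, the swap in the $i$th, and $I_2$ afterwards.
\item[(F4)] The orthogonal sum of four copies of a positive definite rational quadratic space has a rational orthonormal basis. This follows from diagonalization and the four squares theorem.
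\item[(F5)] For a fixed odd prime $p$, every large odd integer congruent to $3$ modulo $p$ is a sum of three primes congruent to $1$ modulo $p$ \cite{Ayoub}.
\item[(F6)] For every $D$-regular graph $F$ with $D>0$ there is $\epsilon>0$ with the following property \cite{BKLO}. A graph on sufficiently many vertices $R$ has an edge decomposition into copies of $F$, provided that its degrees are at least $(1-\epsilon)R$ and divisible by $D$, and its number of edges is divisible by that of $F$.
\end{itemize}

\section{Matrices with Prescribed Entries up to Sign}

Let $V$ be a finite-dimensional rational vector space and $M$ a square matrix over $V$. A matrix $N$ is {\em derived from $M$ with multiplier $\lambda\in\Q_{>0}$} if
\begin{equation}\label{derived}
N=\sqrt\lambda\,P(I\otimes M)Q
\end{equation}
for some unitary matrices $P,Q$. This relation is transitive, and it is preserved by direct sums with a common multiplier.

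\begin{theorem}\label{thm-sign}
Let $\nu$ be a nonempty multiset of nonzero vectors with $\Cov(\nu)\sim\Cov(M)$. There is a matrix derived from $M$ whose nonzero entries are, up to sign, the members of $\nu$, each used equally often. Its multiplier may be replaced by any positive integer multiple.
\end{theorem}

The last assertion follows by taking the Kronecker product with $\Gamma_1+\cdots+\Gamma_k$.

\subsection{Two Operations on the Entries}

In this section, signs and zero vectors in multisets are ignored. A multiset is {\em realizable} if its multiplicities are proportional to those of the entries of a matrix derived from $M$. A {\em move} replaces two members $x,y$ by two copies of $(x+y)/2$ and two copies of $(x-y)/2$. Here $y=0$ is allowed, in which case $x$ is replaced by four copies of $x/2$. Let $\approx$ be the equivalence relation generated by moves. It is compatible with sums of multisets.

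\begin{lemma}\label{lem-move}
Realizability is invariant under $\approx$.
\end{lemma}

\begin{proof}
Let $N$ realize $\mu$, and consider a move on $x,y$. Let $(N_\xi)_{\xi\in\Xi}$ list all row and column permutations of $N$ equally often. At each position $(i,j)$, the entries $N_\xi(i,j)$ form the same multiple $b\mu$. By repeating the list we may take $b$ to be an even integer. Choose a matching $E_{ij}$ on $\Xi$ which pairs $b$ occurrences of $x$ with $b$ occurrences of $y$, and pairs every other nonzero entry with an equal one. If $y=0$, leave these $b$ occurrences of $x$ unmatched.

Let $E$ be the disjoint union of the $E_{ij}$. For $T\subseteq E$, let $\partial T\in\F_2^\Xi$ be the sum of the endpoints of its edges. A {\em layer} is a triple $\alpha=(\xi,T,t)$ with $t\in[t_0]$. By (F1), choose $t_0$ so that the layers index the rows $h_\alpha$ of a real Hadamard matrix, of order $K$ say. Define the row symbols and column symbols
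\[
\rho(\alpha,i)=\Big(i,t,\xi+\partial T,T\setminus\bigcup_jE_{ij}\Big),\qquad
\gamma(\alpha,j)=\Big(j,t,\xi+\partial T,T\setminus\bigcup_iE_{ij}\Big).
\]
Two layers share both symbols at $(i,j)$ exactly when $t=t'$, $T\triangle T'\subseteq E_{ij}$ and $\partial(T\triangle T')=\xi+\xi'$. Since $E_{ij}$ is a matching, for distinct layers this says that $t=t'$ and $T\triangle T'$ is the single edge $\{\xi,\xi'\}$ of $E_{ij}$.

Take the distinct row symbols and column symbols as independent generators of an elementary abelian $2$-group, in its regular representation. With the delay matrices $D_\alpha=\mathrm{diag}_i\,\rho(\alpha,i)$ and $D'_\alpha=\mathrm{diag}_j\,\gamma(\alpha,j)$, put
\[
N'=\frac12\sum_\alpha(D_\alpha N_\xi D'_\alpha)\otimes h_\alpha^Th_\alpha .
\]
This matrix is derived from $N$, and only matched entries overlap in the sum. The matrices $h_\alpha^Th_\alpha$ for two different layers agree in exactly half of their positions. Thus a matched pair $x,y$ gives $K^2/2$ copies of each of $(x\pm y)/2$, and an unmatched $x$ gives $K^2$ copies of $x/2$. In both cases this is $K^2/4$ times the outcome of the move. A move on two equal vectors changes nothing, so $N'$ realizes the required multiset.

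To reverse a move, apply two moves to its four outputs and halve all the other members. This produces four copies of the original multiset with every vector halved. Now multiply the realizing matrix by $2$.
\end{proof}

\begin{lemma}\label{lem-lattice}
Under the hypothesis of Theorem \ref{thm-sign}, there is a matrix $M'$ derived from $M$, with $\Cov(M')\sim\Cov(M)$, whose entries generate the same lattice $L$ as $\nu$.
\end{lemma}

\begin{proof}
The covariance determines the linear span. After scaling $M$, its entries therefore generate a lattice $L_0$ with $dL_0\subseteq L\subseteq L_0$ for some integer $d\ge2$. For $x\in\nu$, choose a direct sum $T$ of copies of $M$ and integer vectors $a,b$ with $a^TTb=x$. Add further copies of $M$, on each of which $a$ or $b$ vanishes. In this way we arrange that each of $a,b$ has a coordinate $1$, that both vanish on one copy, and that $a^Ta=b^Tb=2k$. Here $k=d^j$ with $j\ge2$ is independent of $x$. Put
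\[
N_x=(aa^T-kI)\,T\,(bb^T-kI).
\]
The outer factors are $k$ times real orthogonal matrices. Modulo $kL_0\subseteq dL$ we have $N_x\equiv x\,ab^T$, and $k^2M$ is a submatrix of $N_x$. Hence the entries of $M'=\bigoplus_xN_x$ generate a lattice $L'\subseteq L$ with $L=L'+dL$ and $d^{2j}L\subseteq L'$. Iterating the first relation gives $L'=L$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm-sign}}

Let $\mu$ be the multiset of entries of $M'$. Passing to multiples, assume $\Cov(\mu)=\Cov(\nu)$. Consider multisets in $L[1/2]$ modulo moves. Let $\mathcal K$ be their Grothendieck group tensored with $\Q$, and let $\langle x\rangle$ be the class of $x$. Then $\langle0\rangle=0$ and $\langle x\rangle=4\langle x/2\rangle$, so
\[
\langle x+y\rangle+\langle x-y\rangle=2\langle x\rangle+2\langle y\rangle .
\]
By the Jordan--von Neumann argument, $\frac14(\langle x+y\rangle-\langle x-y\rangle)$ is biadditive. Therefore $\langle x\rangle$ is a linear function of $x\otimes x$, and $\mu,\nu$ have the same class in $\mathcal K$. This means that
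\begin{equation}\label{catalyst}
a\mu+\kappa\approx a\nu+\kappa
\end{equation}
for some integer $a>0$ and multiset $\kappa$. By repetition, (\ref{catalyst}) holds for every multiple of $a$ with the same $\kappa$.

Consider the vectors which occur in a multiset equivalent to some multiple of $\mu$. They include $0$ and the members of $\mu$, and they are closed under negation and under $(x,y)\mapsto(x+y)/2$. They are also closed under doubling, since four copies of $x$ are equivalent to the single vector $2x$. Hence they form all of $L[1/2]$. The same is true for $\nu$. So for some multiple $b$ of $a$ we have $b\mu\approx\kappa+\rho$ and $b\nu\approx\kappa+\rho'$, and then
\[
2b\mu\approx b\mu+\kappa+\rho\approx b\nu+\kappa+\rho\approx b\nu+b\mu .
\]
Symmetrically, $2b\nu\approx b\nu+b\mu$. By Lemma \ref{lem-move}, $\nu$ is realizable. A direct sum makes the multiset of entries an integer multiple of $\nu$. \qed

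\section{Removing the Signs}

Now let $V$ be an $\A$-bimodule. In other words, $G$ has commuting left and right linear actions on $V$, and $\sum_ggx=\sum_gxg=0$ for all $x$. From here on, $P$ and $Q$ in (\ref{derived}) may be unitary matrices over $\A\otimes\C$.

\begin{theorem}\label{thm-pos}
Let $\nu$ and $M$ be as in Theorem \ref{thm-sign}, with $\nu$ invariant under both actions of $G$, and let $e\ge1$. There is a matrix derived from $M$ with entries in $\nu\cup\{0\}$ whose multiplier is the $e$th power of an integer.
\end{theorem}

Fix an odd prime $p>\sigma$. For $f:\F_p\to V$ and an additive character $\psi$, put $\hat f(\psi)=\sum_tf(t)\psi(t)$. Translation of $f$ by $\tau$ multiplies $\hat f(\psi)$ by $\psi(\tau)$. We first show that translations can imitate signs at all nontrivial characters.

\begin{lemma}\label{lem-gauss}
For any signs $\epsilon_{ab}$ $(a,b\in[m])$ there are matrices $\tau_{ab}$ of order $p^m$ over $\F_p$ with the following property. For every $\psi\ne1$ there are complex unitary matrices $P_a,Q_b$ such that the entrywise image $\psi(\tau_{ab})$ equals $p^{m/2}\epsilon_{ab}P_aQ_b$.
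\end{lemma}

\begin{proof}
Choose $c_{ab}\in\F_p^*$ of quadratic character $\epsilon_{ab}$, and let $g_\psi=\sum_t\psi(t^2)$. For $x,y,z\in\F_p^m$ put
\[
P_a(x,z)=p^{-m/2}\psi\Big(\sum_jc_{aj}z_j^2+x\cdot z\Big),\qquad
Q_b(z,y)=g_\psi^{-1}\psi(z_by_b)\prod_{j\ne b}\delta_{z_j,y_j}.
\]
Completing the square gives the assertion with
$\tau_{ab}(x,y)=\sum_{j\ne b}(c_{aj}y_j^2+x_jy_j)-(x_b+y_b)^2/(4c_{ab})$.
\end{proof}

Theorem \ref{thm-pos} is proved in the next three subsections.

\subsection{The Nontrivial Characters}

Choose $x\in\nu$ uniformly. Define $f^+,f^-,f^0:\F_p\to\nu\cup\{0\}$ by placing, respectively,
\[
x,\qquad (gx)_{g\ne1},\qquad (gx)_{g\in G}
\]
at uniformly random distinct points, with zeros elsewhere. The three placements are independent. The sums of these functions are $x,-x,0$.

Let $\bar V$ be the space of functions $\F_p\to V$ modulo constants, identified with the zero-sum functions. Suppose that values $v_t$ with sum $v$ are placed in random order. The image in $\bar V$ has mean zero and second moment
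\[
\frac1{p-1}\Big(\sum_tv_t\otimes v_t-\frac1p\,v\otimes v\Big)\otimes(I-J/p).
\]
Since $\nu$ is invariant, each of $f^+,f^-,f^0$ has second moment proportional to $\Cov(\nu)\otimes(I-J/p)$.

Consider tuples of functions with $2p+2$ slots, indexed by $+,-,0,\ldots,2p-1$. Let $\nu_1$ consist of the tuples $(f^+,f^-,0,\ldots,0)$ and $(f^-,f^+,0,\ldots,0)$, in equal numbers, and the tuples whose only nonzero component is $f^0$ in one of the slots $0,\ldots,2p-1$. Choose the proportions so that all slots have equal covariance in $\bar V$. Different slots are uncorrelated.

For $t\in\F_p$, form the tuple-valued matrix with $\Gamma_i\otimes M\delta_t$ in slot $i$, where $\delta_t$ is the indicator function of $t$. The direct sum of these $p$ matrices has covariance proportional to $\Cov(\nu_1)$, because the $\Gamma_i$ have disjoint supports. Apply Theorem \ref{thm-sign} over $\bar V^{2p+2}$. Write the nonzero entry at $(a,b)$ as $\epsilon_{ab}$ times a member of $\nu_1$, using all members equally often. Replace this entry by the matrix of translates of that member by the entries of $\tau_{ab}$, and replace zero entries by zero blocks.

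The slots now give matrices $Z_i$ whose entries are functions $\F_p\to\nu\cup\{0\}$. They have the following properties.
\begin{itemize}
\item[(1)] Their supports are disjoint, except that $Z_+$ and $Z_-$ have the same support.
\item[(2)] By Lemma \ref{lem-gauss}, for every $\psi\ne1$ there are unitary $P,Q$ such that $\hat Z_i(\psi)=\sqrt\lambda\,P(I\otimes\Gamma_i\otimes M)Q$ for all $i$. The rational number $\lambda$ is independent of $\psi$.
\item[(3)] At the trivial character, $\hat Z_\pm(1)=\pm S$ and $\hat Z_i(1)=0$ for $i\ge0$. The nonzero entries of $S$ are, up to sign, the members of $\nu$, each used equally often.
\end{itemize}

\subsection{The Trivial Character}

Let $\nu_2$ consist of all matrices $DSD'$, where $D,D'$ are monomial matrices with nonzero entries in $G$. Two different positions of $DSD'$ are uncorrelated, since they lie in different rows or columns and $\sum_gg=0$. At each single position the covariance is the same multiple of $\Cov(\nu)$.

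Regard $M\otimes O$ as a block matrix, where $O$ is a signed permutation matrix of the same order as $S$. The direct sum over all $O$ has covariance proportional to $\Cov(\nu_2)$. Apply Theorem \ref{thm-sign} to the vector space of blocks. We obtain a block matrix $T$, with blocks $0$ or $\pm DSD'$, which is derived from $M$. Its multiplier $\omega$ can be any multiple of a fixed rational number.

Choose $\omega$ to be a large $e$th power such that $\omega/\lambda$ is an integer divisible by $2p$. By (F5),
\[
\omega/\lambda=1+\ell_1+\cdots+\ell_{2p-1}
\]
for primes $\ell_i\equiv1\pmod p$, of which $2p-4$ can be fixed in advance. By (F2) there are matrices $C_i$, whose entries are translations or zero, such that $\psi(C_i)\psi(C_i)^*=\ell_iI$ for $\psi\ne1$. Let $B_i$ be $\left[\begin{smallmatrix}0&C_i\\C_i^*&0\end{smallmatrix}\right]$ acting on the $i$th factor of a common Kronecker product. The matrices $\psi(B_i)$ are Hermitian, commute, and have squares $\ell_iI$. For $j\in\{+,-,0\}$ put
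\[
F_j=Z_j\otimes I+\sum_{i=1}^{2p-1}Z_i\otimes B_i .
\]
By (1), its entries are functions $\F_p\to\nu\cup\{0\}$. The Hermitian matrix $\Gamma_j\otimes I+\sum_i\Gamma_i\otimes\psi(B_i)$ has square $(\omega/\lambda)I$. Hence, by (2), $\hat F_j(\psi)$ is derived from $M$ with multiplier $\omega$ for all $\psi\ne1$. By (3), $\hat F_\pm(1)=\pm S\otimes I$ and $\hat F_0(1)=0$.

\subsection{Combining the Characters}

Let $T$ have $m$ block rows. Choose $n\equiv1\pmod e$ with $r=(p^n-1)/(p-1)\ge2m$. The nonzero blocks of $I_r\otimes T$ lie on fewer than $2m$ cyclic block diagonals. Select $r$ cyclic diagonals including these, and assign to them pairwise nonproportional nonzero linear forms $\phi_d$ on $\F_p^n$.

On the selected diagonals, replace each block $\pm DSD'$ by $(D\otimes I)F_\pm(D'\otimes I)$, and each zero block by $F_0$. All other blocks remain zero. Finally, replace each function $f$ on diagonal $d$ by the matrix $(f(\phi_d(x-y)))_{x,y\in\F_p^n}$. The resulting matrix has entries in $\nu\cup\{0\}$.

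The Fourier transform of $\F_p^n$ splits it into a direct sum. The trivial character gives $p^{n-1}I_r\otimes T\otimes I$. Each nontrivial character factors through exactly one $\phi_d$, and only that diagonal contributes to it. Thus every summand is derived from $M$ with multiplier $p^{2(n-1)}\omega$, which is an $e$th power. \qed

\section{GH Matrices over Abelian Groups}

\begin{theorem}\label{thm-gh}
There is a GH matrix over $G$ of order $L^2$ for some multiple $L$ of $\sigma$.
\end{theorem}

\subsection{Auxiliary Weighing Matrices}

\begin{lemma}\label{lem-aux}
\begin{itemize}
\item[(1)] For arbitrarily large $n$ there is a $G$-weighing matrix of order $n$ and weight $n-1$.
\item[(2)] There is a $G$-weighing matrix $Z+W\otimes J_\sigma$ with the following properties. The matrix $W$ is a $G$-weighing matrix of some weight $d$. The matrix $Z$ has $(\sigma-1)d$ nonzero blocks in each block row and column, and each is a circulant whose first row lists $G$.
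\item[(3)] There is a $(0,1)$-matrix $\Delta$ such that, for every prime $\ell\equiv1\pmod{2\sigma}$, some $G$-weighing matrix has support $\Delta\otimes J_{\ell+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) For a prime $q\equiv-1\pmod\sigma$, label the lines through the origin of $\F_q^2$ by the elements of $G$, equally often. Define $f$ as in Example \ref{ex-spread}. Now $f(0)=0$, and $Q=(f(x-y))$ satisfies $QQ^*=q^2I-J$ and $QJ=0$. Border $Q$ by ones, with a zero in the corner.

For the other parts put $C_G=\sigma^{-1}\sum_gg\otimes g$. If $a:\Z_\sigma\to G$ is a random bijection, then $a(i)\otimes a(j)$ has mean $C_G$ for $i=j$, and $-C_G/(\sigma-1)$ otherwise.

(2) Let $V$ be the space of circulants of order $\sigma$ over $\A$. Let $M$ be diagonal, with entries $g\tau$ for all $g\in G$ and all cyclic shifts $\tau$. Let $\nu$ consist of the circulants listing $G$ and the matrices $gJ$, with total multiplicities in the ratio $(\sigma-1):1$. In terms of first rows, both covariances are proportional to $(\delta_{ij}C_G)$. Theorem \ref{thm-pos} gives a $G$-weighing matrix $Z+W\otimes J$, of weight $\omega$ say. Separating the constant and zero-sum vectors in each block gives $WW^*=\omega\sigma^{-2}I$ and $ZZ^*=Z^*Z=\omega I\otimes(I-J/\sigma)$. The block counts are read from the diagonals.

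(3) Take symmetric $A_i$ ($i\in\Z_\sigma$) from (F2). By (F4), four copies of the nontrivial part of the regular representation of $\Z_\sigma$ form a representation $\rho$ by rational orthogonal matrices. Put $B=\sum_i\rho(i)\otimes A_i$. Then $BB^T=\ell I$, so
\[
\bigoplus_{g\in G}g\begin{bmatrix}B&I\\-I&B^T\end{bmatrix}
\]
is $\sqrt{\ell+1}$ times a unitary matrix over $\A$. It is the image of a matrix $M$ over $V=\A^{\Z_\sigma}\oplus\A$ under $(a,b)\mapsto\sum_ia(i)A_i+bI$. As the $A_i$ are symmetric, $M$ can be chosen independently of $\ell$.

Let $\nu$ consist of all pairs $(a,b)$ with $a$ a bijection onto $G$ and $b\in G$. The normalized trace of $\rho(i-j)$ is $1$ for $i=j$ and $-1/(\sigma-1)$ otherwise. Hence $\Cov(M)\sim\Cov(\nu)$. Apply Theorem \ref{thm-pos} once, and then substitute the $A_i$ for each $\ell$. Every member of $\nu$ becomes a full matrix with entries in $G$.
\end{proof}

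\subsection{Resolvable Weighing Matrices}

\begin{definition}
A $G$-weighing matrix is {\em $(c,K)$-resolvable} if its rows split into classes of $c$ rows such that the supports in each class partition the columns, and the classes split into groups of $K$ classes inducing the same partition.
\end{definition}

Such a matrix of weight $L$ has $L$ classes and order $cL$.

\begin{lemma}\label{lem-res}
There is $c$ such that a $(c,\sigma(\ell+1))$-resolvable $G$-weighing matrix exists for every prime $\ell\equiv1\pmod{2\sigma}$.
\end{lemma}

\begin{proof}
Take the Kronecker products of $Z$ and of $W\otimes J_\sigma$ with the matrix in Lemma \ref{lem-aux}(3). Regard them as block matrices $Z_1,Z_2$ with blocks of order $K=\sigma(\ell+1)$, each full or zero. Their block patterns are independent of $\ell$ and regular, of degrees $d_1=(\sigma-1)d_2$ and $d_2$. Put $\Theta_2=(J_\sigma/\sigma)\otimes I$ and $\Theta_1=I-\Theta_2$. Every block $B$ of $Z_i$ satisfies $B=\Theta_iB\Theta_i$, and $Z_iZ_i^*=\omega I\otimes\Theta_i$ with a common $\omega$. In this proof, rows and columns mean block rows and block columns.

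Fix $n\ge\sigma$ as in Lemma \ref{lem-aux}(1), so large that the rows of $Z_i$ can be identified with distinct elements of $[nd_i]$. Take one copy of $Z_i$ for each permutation $\kappa$ of $[nd_i]$, and give row $a$ of that copy the colour $\kappa(a)$.

For each column $b$, choose a permutation $\pi_b$ of order $n$ whose powers carry the support of $b$ to the parts of a partition of $[nd_i]$. Group together the columns $b$ of the copies $\kappa\pi_b^j$, $j\in[n]$. Such a group meets each colour exactly once. In the direct sum of the copies, multiply each group on the right by the matrix in Lemma \ref{lem-aux}(1). The result $Z_i'$ still has full or zero blocks with entries in $G\cup\{0\}$. Each of its columns meets $(n-1)d_i$ rows, all of different colours.

Put $t=(n-1)(d_1+d_2)$. Since $n\ge\sigma$, we have $nd_i\le t$, so all colours lie in $[t]$. Let $Z_i''$ be a direct sum of copies of $Z_i'$ in which all permutations of the $t$ colours are applied equally often. Choose the numbers of copies so that $Z_1''$ and $Z_2''$ have the same order.

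In $Z_i''$, every set of $(n-1)d_i$ colours occurs at equally many columns, and every colour occurs on equally many rows. We can therefore order the columns so that corresponding columns of $Z_1''$ and $Z_2''$ have complementary colour sets, and the rows so that corresponding rows have equal colours. The supports are then disjoint. Since $\Theta_1\Theta_2=0$, the sum $Z_1''+Z_2''$ is a $G$-weighing matrix. Each of its columns meets each colour exactly once. Thus each colour gives $K$ classes with the same partition. The number $c$ of rows of one colour depends only on the block patterns, and so not on $\ell$.
\end{proof}

\begin{lemma}\label{lem-product}
If $(c,K)$-resolvable and $(c,K')$-resolvable $G$-weighing matrices exist, then so does a $(c,KK')$-resolvable one.
\end{lemma}

\begin{proof}
Write the matrices as arrays $(P_{xy})$ and $(P'_{x'y'})$ of $c\times c$ blocks whose block rows are the classes. Order the rows so that classes in one group have identical supports. Every block has exactly one nonzero entry in each column, and so does every product $P_{xy}P'_{x'y'}$. These products form a $G$-weighing matrix with classes $(x,x')$, as is seen by summing first over $y'$ and then over $y$. The supports in a class depend only on the groups of $x$ and $x'$.
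\end{proof}

\subsection{The Proof of Theorem \ref{thm-gh}}

Choose a prime $\ell\equiv1\pmod{2\sigma}$ which is congruent to $-1$ modulo every prime dividing $c$ but not $2\sigma$. Then $c$ divides a power of $\sigma(\ell+1)$. By Lemmas \ref{lem-res} and \ref{lem-product}, there is a $(c,c)$-resolvable matrix whose weight $L$ is divisible by $\sigma$.

In group $j\in[L/c]$, let $v_{j,i,t}$ be the row of class $t$ supported on part $i$, for $i,t\in[c]$. Put
\[
B_j=\sum_{i,t}v_{j,i,t}^*\,v_{j,t,i}.
\]
Exactly one term contributes to each entry, so $B_j$ is full with entries in $G$. Orthogonality of the rows gives $B_jB_{j'}^*=0$ for $j\ne j'$, and $\sum_jB_jB_j^*=L^2I$. Hence the block circulant with blocks $B_j$ is a GH matrix of order $(L/c)\cdot cL=L^2$. \qed

\section{Decompositions into Flat Subspaces}

Theorem \ref{thm-main} for a multiple of $s$ implies it for $s$, by reducing the letters modulo $s$. So we assume that $s=t^4$ with $t$ even, and take $G=\Z_2\times\Z_s$. Put $C=s^{-1}\sum_ie_i\otimes e_i$. Note that $C^2=C$ in the ring $\Lambda\otimes\Lambda$.

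For a finite set $Y$, let $\Q^Y_0$ be the space of zero-sum functions on $Y$. A {\em copy} of $P\subseteq\Q^Y$ on a set $X$ is its pullback along a map $X\to Y$ with fibres of equal size.

\begin{definition}
A subspace $P\subseteq\Q^Y$ is {\em flat} if there is a random map $f:Y\to\Z_s$ such that the mean of $e_{f(y)}\otimes e_{f(z)}$ is $\kappa(y,z)C$, where $\kappa$ is a positive multiple of the orthogonal projection onto $P$.
\end{definition}

In this case $e_f\in P\otimes\Lambda$ for every outcome $f$, since its components orthogonal to $P$ have second moment zero.

\begin{theorem}\label{thm-tile}
There is a set $Y$ of even size and an orthogonal decomposition $\Q^Y_0=\bigoplus_iP_i$ such that
\begin{itemize}
\item[(1)] each $P_i$ is flat;
\item[(2)] for each $i$, some action of $G$ on $Y$ preserves $P_i$ and fixes no nonzero vector in it;
\item[(3)] for every $m\ge1$, the space $\Q_0^{Y^m}$ is an orthogonal sum of $(|Y|^m-1)/(|Y|-1)$ copies of each $P_i$.
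\end{itemize}
\end{theorem}

\begin{proof}
Let $L$ be as in Theorem \ref{thm-gh}, and put $h=L^4/s=(L/t)^4\ge s$. Since $L/t$ is even, (F1) gives a real Hadamard matrix of order $h$. Let its rows be $v_0=1,v_1,\ldots,v_{h-1}$. Choose $k$ with $2^k-1\ge k(h-1)$, and put
\[
Y_0=[h]^k,\qquad Y=Y_0\times\Z_s^k .
\]
Then $|Y|=L^{4k}$ is the order of a GH matrix over $G$.

The space $\Q_0^{Y_0}$ is the orthogonal sum of the $k(h-1)$ spaces
\[
Q_{j,a}=\{\phi(x_1,\ldots,x_{j-1})v_a(x_j):\phi\text{ arbitrary}\},\qquad 1\le j\le k,\quad 1\le a<h.
\]
For a nonempty $S\subseteq\{1,\ldots,k\}$, let $U_S$ consist of the functions on $\Z_s^k$ which depend only on the coordinates in $S$ and have zero sum in each of them. The rest of $\Q_0^Y$ is the orthogonal sum of the $2^k-1$ spaces $\Q^{Y_0}\otimes U_S$. Assign a different $S$ to each $Q_{j,a}$. Let the $P_i$ be the spaces $Q_{j,a}\oplus(\Q^{Y_0}\otimes U_S)$, together with the spaces $\Q^{Y_0}\otimes U_S$ for the unassigned $S$.

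For (2), let $\Z_s$ translate one coordinate in $S$. If $S$ is assigned to $Q_{j,a}$, let $\Z_2$ act on $x_j$ by an involution which changes the sign of $v_a$. Otherwise let it act trivially.

For (1), choose independent uniform permutations $\pi_{x,l}$ of $\Z_s$ for $x\in Y_0$ and $l\in S$, and put $z(x,y)=\sum_{l\in S}\pi_{x,l}(y_l)$. The mean of $e_{z(x,y)}\otimes e_{z(x',y')}$ is $\kappa_1C$, where
\[
\kappa_1=\delta_{x,x'}\Big(\frac{-1}{s-1}\Big)^{\#\{l\in S:\,y_l\ne y'_l\}} .
\]
This is the projection onto $\Q^{Y_0}\otimes U_S$, normalized to have unit diagonal. So that space is flat.

Next choose, independently of $z$, distinct $b,b'\in\Z_s$ and signs $\eta(x_1,\ldots,x_{j-1})$, all uniformly. Modify $z$ by changing the value $b'$ to $b$ where $\eta v_a(x_j)=1$, and $b$ to $b'$ where $\eta v_a(x_j)=-1$. Given $b,b',\eta$, the new letter at $(x,y)$ has mean $\eta v_a(x_j)(e_b-e_{b'})/s$. Its deviation from this mean is a zero-sum function of $z(x,y)$. The second moments are therefore
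\[
(\beta\kappa_0+(1-\beta)\kappa_1)C,\qquad\beta=\frac2{s(s-1)},
\]
where $\kappa_0$ is the projection onto $Q_{j,a}$ normalized to have unit diagonal. The normalized projection onto $P_i$ is the same combination with $\beta$ replaced by
\[
\frac{\dim Q_{j,a}}{\dim P_i}\le\frac{h^{k-1}}{h^k(s-1)}\le\beta .
\]
A mixture of the modified and unmodified maps shows that $P_i$ is flat.

For (3), write $\Q_0^{Y^m}=\bigoplus_{j<m}\bigoplus_i\Q^{Y^j}\otimes P_i$. Take a GH matrix $(g_{ab})$ over $G$ indexed by $Y^j$. Each row $a$ defines a copy of $P_i$ inside $\Q^{Y^j}\otimes P_i$, through the map $(b,y)\mapsto g_{ab}y$. Different rows give orthogonal copies, since $\sum_gg$ vanishes on $P_i$. By dimension, these $|Y|^j$ copies fill $\Q^{Y^j}\otimes P_i$.
\end{proof}

\section{Construction of Full Universal Matrices}

We construct one sparse matrix for the constant functions and another for the spaces $P_i$, and then fit their supports together.

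\subsection{The Constant Functions}

\begin{lemma}\label{lem-W}
There is $e=e(s)$ such that every $e$th power $w$ of a positive integer is the weight of a symmetric universal matrix $W$ with the following properties. Its entries are letters or zero, its diagonal entries are $e_0$, and its order divides $2^aw$ for some $a$.
\end{lemma}

\begin{proof}
Fix a large multiple $e'$ of Euler's function $\varphi(s)$, and let $q$ be the $e'$th power of a prime power. Then $q>s^2(s+1)$, and $q$ is $0$ or $1$ modulo each prime power dividing $s$. We construct $W$ of weight $q^{2s}$ and order $2^aq^{s+1}$. Kronecker products then prove the lemma with $e=2se'$.

We first partition the points of $\mathrm{PG}(s,q)$, other than one point $o$, into collinear sets of size $s$. The lines through $o$ are the points of a space $\mathrm{PG}(s-1,q)$. Their number $v=1+q+\cdots+q^{s-1}$ satisfies $qv\equiv0\pmod s$. List them as $p_1,\ldots,p_v$ along a Singer cycle. Choose a set $T_1$ of $s-1$ further points on the line $p_1p_2$, and let $T_j$ be its Singer translate on $p_jp_{j+1}$.

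For $1\le j<v$, take $T_j\cup\{p_j\}$ with multiplicity $jq\bmod s$, and $T_j\cup\{p_{j+1}\}$ with multiplicity $(-jq)\bmod s$. Every $p_j$ is covered at most $s(s+1)$ times, and the number of times is congruent to $q$ modulo $s$.

Each of these sets consists of $s$ coplanar lines through $o$. Treat the sets in turn, and intersect the $s$ lines with a line of their plane which avoids $o$ and all points already used. This is possible: there are $q^2$ lines avoiding $o$, fewer than $q$ used points lie on the $s$ lines, and each excludes $q$ choices. Afterwards the number of unused points other than $o$ on each line through $o$ is divisible by $s$. Grouping these points completes the partition.

Regard the points as linear forms on $\F_q^{s+1}$. For a part $\{\phi_0,\ldots,\phi_{s-1}\}$, put $f=\sum_ie_i1_{\ker\phi_i}$. A vector lies in none, one or all of these kernels, so each value of $f$ is a letter or zero. The Fourier transform of $f$ is $q^se_i$ on the nonzero multiples of $\phi_i$, and zero elsewhere. For $o$, put $f=e_01_{\ker o}$. Its transform is $q^se_0$ on all multiples of $o$, and zero elsewhere. Thus the supports of the transforms partition the dual space.

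Form a block matrix indexed by $\F_2^a$, for large $a$. Assign distinct elements $d\in\F_2^a$ to these functions, with $d=0$ for $o$. Put $(f(x-y))$ at the positions $(b,b+d)$, and zero blocks elsewhere. After the Fourier transform, this symmetric matrix has exactly one nonzero entry in each row and column, equal to $q^s$ times a letter. So it is universal of weight $q^{2s}$.
\end{proof}

\subsection{The Flat Subspaces}

Identify $\End(P_i)$ with the $Y\times Y$ matrices whose rows and columns lie in $P_i$.

\begin{lemma}\label{lem-Z}
There are an $e$th power $w$ and a square block matrix $Z$, with blocks indexed by $Y\times Y$, such that
\begin{itemize}
\item[(1)] each nonzero block has only letters as entries and lies in $\End(P_i)\otimes\Lambda$ for some $i$;
\item[(2)] for every substitution $u$, $Z(u)$ is $\sqrt w\,|Y|$ times a unitary operator on the vectors with zero sum in each block;
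\item[(3)] each block row and block column has $w(|Y|-1)$ nonzero blocks.
\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{thm-tile}(2), $V=\bigoplus_i\End(P_i)\otimes\Lambda$ is an $\A$-bimodule. Let $f,f'$ be independent random maps showing that $P_i$ is flat, and let $\nu_i$ be the distribution of the block $(e_{f(y)+f'(y')})_{y,y'}$. This block lies in $\End(P_i)\otimes\Lambda$. Its second moment at the positions $(y,y')$ and $(z,z')$ is
\begin{equation}\label{iso}
\kappa(y,z)\kappa(y',z')C .
\end{equation}
Averaging $\nu_i$ over the two actions of $G$ makes it invariant and preserves (\ref{iso}).

By (F4), four copies of $P_i$ have a rational orthonormal basis. The signed permutation matrices in this basis are $4\times4$ matrices over $\End(P_i)$. Let $M_i$ be the direct sum of all their products with the letters. Random signed permutation matrices have the same second moments as Haar orthogonal matrices, so $\Cov(M_i)$ is proportional to (\ref{iso}). By taking direct sums, give all $M_i$ the same order.

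Let $M$ be the direct sum of the matrices $|Y|\sum_i\pm M_i$ over all choices of signs. Different summands of $V$ are then uncorrelated. Hence $\Cov(M)\sim\Cov(\nu)$, where $\nu$ is the union of the $\nu_i$ in suitable proportions. Let $Z$ be given by Theorem \ref{thm-pos}, with multiplier $w$. Then (1) holds. Unitary matrices over $\A\otimes\C$ act unitarily on sums of copies of $P_i\otimes\C$, which gives (2). Taking traces of the diagonal blocks of $Z(u)Z(u)^*$ and $Z(u)^*Z(u)$ gives (3).
\end{proof}

\subsection{The Proof of Theorem \ref{thm-main}}

Let $Z$ have $n_0$ block rows, and let $F$ be the bipartite graph of its nonzero blocks. It is regular of degree $D=w(|Y|-1)$ and has $n_0D$ edges. Put
\[
X=Y^m,\qquad R=w|X|,\qquad r=1+|Y|+\cdots+|Y|^{m-1}.
\]
Let $n_1$ be the largest divisor of $2n_0$ coprime to $|Y|$, and let $m$ be a large multiple of $n_1\varphi(n_1)$. Then $n_1\mid r$, and so $2n_0\mid Rr$.

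Since $|Y|$ is even, a direct sum of copies of the matrix in Lemma \ref{lem-W} has order $R$. Denote it again by $W$. Its zero entries form a simple graph on $R$ vertices, regular of degree $R-w=rD$, with $RrD/2$ edges. By (F6), this graph decomposes into copies of $F$. Every vertex lies in exactly $r$ of them.

At each vertex, and for each $i$, assign the $r$ copies of $P_i$ in $\Q_0^X$ bijectively to the $r$ copies of $F$ through that vertex. Define an $R\times R$ block matrix $H$, with blocks indexed by $X\times X$, as follows.
\begin{itemize}
\item If $W_{ab}\ne0$, put $H_{ab}=W_{ab}J$.
\item Otherwise $ab$ is an edge of a copy of $F$, with $a$ on its row side, say. Let $B\in\End(P_i)\otimes\Lambda$ be the corresponding block of $Z$. Let $\phi_a,\phi_b:X\to Y$ define the copies of $P_i$ assigned to this copy of $F$ at $a$ and $b$. Put $H_{ab}(x,x')=B(\phi_a(x),\phi_b(x'))$ and $H_{ba}=H_{ab}^T$.
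\end{itemize}
The matrix $H$ is symmetric, and all its entries are letters.

The space $\Q^R\otimes\Q^X$ is the orthogonal sum of the block-constant functions and of the subspaces assigned to the copies of $F$. On the first summand $H$ acts as $|X|W$. On each other summand it acts as
\[
\frac{|X|}{|Y|}\begin{bmatrix}0&Z\\Z^T&0\end{bmatrix}.
\]
We have $Z^T(u)=Z(u^*)^*$, where $u^*=(u_i^*)$ is again a substitution. Hence on every summand $H(u)$ is $\sqrt w\,|X|$ times a unitary operator. The order of $H$ is $n=R|X|=w|X|^2$, which tends to infinity with $m$. \qed

\subsection{Characterization of the Alphabets}

\begin{theorem}\label{thm-iff}
Let $S$ be a finite set of unitary matrices of the same order. If some nonempty sum of elements of $S$, with repetitions allowed, is zero, then there are Hadamard matrices over $S$ of arbitrarily large order. The converse holds if the entries of the matrices in $S$ lie in a cyclotomic field.
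\end{theorem}

\begin{proof}
The first assertion follows from Theorem \ref{thm-main}. Conversely, let $H$ be a Hadamard matrix of order $n$ over $S$, and let $\gamma$ be an automorphism of the cyclotomic field. Since $\gamma$ commutes with complex conjugation, $H^\gamma$ is also a Hadamard matrix. So the average of its blocks has norm at most $n^{-1/2}$.

Along a subsequence with $n\to\infty$, the frequencies of the elements of $S$ converge to a probability vector $(p_u)$. It satisfies $\sum_up_uu^\gamma=0$ for all $\gamma$. The conjugates of a rational basis of the field form an invertible matrix, so these equations are equivalent to a rational linear system. That system has a nonzero nonnegative real solution, and hence a nonzero nonnegative integer solution.
\end{proof}

\begin{example}
Let $\zeta_k$ be a primitive $k$th root of unity. The six numbers
\[
\zeta_5,\ \zeta_5^2,\ \zeta_5^3,\ \zeta_5^4,\ -\zeta_3,\ -\zeta_3^2
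\]
have sum zero, and every rational linear relation among them is a multiple of this one. Thus they contain no regular polygon centred at $0$ and have no vanishing sum of prime power length. By Theorem \ref{thm-iff}, they are the entries of arbitrarily large complex Hadamard matrices.
\end{example}

\begin{corollary}
Each array in Theorem \ref{thm-main} becomes a GH matrix under every bijection from the letters to any group of order $s$. In particular, the conjecture recorded in \cite{Hiramine,Kido} is false.
\end{corollary}

\begin{proof}
The group elements, acting on the zero-sum subspace of the regular representation, form a substitution. For two distinct rows, $\sum_yh_{xy}h_{x'y}^{-1}$ vanishes on this subspace. It is therefore a multiple of the sum of all the group elements.
\end{proof}

\section{Concluding Remarks}

Every vanishing sum of unitary matrices supports arbitrarily large Hadamard matrices, and the arrangement of the entries can be chosen to depend only on the length of the sum. Over cyclotomic fields this condition is also necessary. Two questions are not answered here.

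First, the orders obtained are extremely large, whereas order $s^2$ suffices when $s$ is a prime power. The smallest order of a full universal matrix on six letters is not determined, nor is it shown that the order can be polynomial in $s$.

Second, the converse in Theorem \ref{thm-iff} uses the fact that the Galois conjugates of the alphabet are again unitary. It remains open whether some other finite set of unimodular numbers, with no vanishing sum, contains the entries of arbitrarily large complex Hadamard matrices.

\end{document}
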